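\documentclass[12pt]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\dbC}{\mathbb{C}}
\newcommand{\dbF}{\mathbb{F}}
\newcommand{\dbZ}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\Lam}{\Lambda}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title{Galois cohomology and Frobenius identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime number. We prove an infinite family of identities which hold in the mod-$p$ cohomology ring of every absolute Galois group, but are not formal consequences of the presentation of this ring given by the norm residue theorem. The first of them says that if $a,c$ have degree $1$ and $ab_i=cd_i$ for $i=1,\ldots,p$, then $ab_1\cdots b_p=cd_1\cdots d_p$. We show that it accounts for all further relations between degree $1$ classes of this kind. As a consequence, there is a finite purely quadratic Koszul algebra which embeds in the Galois cohomology of no field. Moreover, embeddability cannot be tested on a bounded number of generators.
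\end{abstract}

\maketitle

\section{Introduction}
Fix a prime number $p$. For a field $F$ with absolute Galois group $G_F$, let $H^*(F)=H^*(G_F,\dbF_p)$. We write cup products by juxtaposition. Suppose that $F$ contains a root of unity of order $p$. By the Rost--Voevodsky theorem \cite{Voe}, the ring $H^*(F)$ is then \textsl{purely quadratic}: it is generated in degree $1$, subject to relations of the form $xy=0$ with $x,y\in H^1(F)$. Building on \cite{CEM}, Efrat and Min\'a\v c \cite{EM} deduced that $H^*(F)$ and a canonical $2$-step nilpotent quotient $(G_F)_{[3]}$ of $G_F$ determine each other. So the problem of describing these quotients is the problem of describing the rings $H^*(F)$.

When $H^1(F)$ is finite, the answer is provided by Efrat's elementary type conjecture, recently proved by Pstr\k{a}gowski \cite{Pst}. Far less is known for general fields, and some expected restrictions have turned out to be false. Galois cochain algebras need not be formal \cite{MS1}, and the Massey vanishing conjecture fails for odd $p$ \cite{MTT}. Bar-On and Efrat \cite{BE} showed that, up to embedding, there is no further restriction in degrees $\leq2$. Namely, if $A$ is a purely quadratic graded-commutative algebra (with the usual extra structure when $p=2$), then the product $A_1\times A_1\to A_2$ embeds in the cup product of some field.

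This product determines $A$, so one might expect that all of $A$ embeds in some $H^*(F)$. We show that this is false for every $p$, because Galois cohomology satisfies additional identities in higher degrees.

Let $a_1,\ldots,a_r\in H^1(F)$, where $r\geq2$. A \textsl{syzygy} of these classes is a tuple $(b_1,\ldots,b_r)$ of classes of the same positive degree with $\sum_ja_jb_j=0$. Put
\[
k=(r-1)(p-1).
\]
For $1\leq j\leq r$, let $\calF_j$ be the set of maps $f\colon\{1,\ldots,k\}\to\{1,\ldots,r\}\setminus\{j\}$ which take each value exactly $p-1$ times.

\begin{thmA}
Let $F$ be any field, let $a_1,\ldots,a_r\in H^1(F)$, and let $(b_{i1},\ldots,b_{ir})$, $i=0,1,\ldots,k$, be syzygies of these classes. Then the class
\begin{equation}
\label{Pi}
\Pi=\sum_{j=1}^r\ \sum_{f\in\calF_j}a_j\,b_{0j}\,b_{1,f(1)}\cdots b_{k,f(k)}
\end{equation}
is zero.
\end{thmA}

The proof is given in \S\ref{section identities}. For $r=2$ the identity takes the form
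\begin{equation}
\label{two slots}
ab_i=cd_i\quad(i=1,\ldots,p)\qquad\Longrightarrow\qquad ab_1\cdots b_p=cd_1\cdots d_p .
\end{equation}
If $c=\lambda a$ and $b_i=\lambda d_i$ for a scalar $\lambda$, then (\ref{two slots}) amounts to $\lambda^p=\lambda$. This explains the title, and shows that the identity fails in exterior algebras over $\dbF_{p^2}$.

For $p=2$ and classes of degree $1$, (\ref{two slots}) is an easy consequence of the common slot theorem for quaternion algebras. For odd $p$ it may be viewed as a substitute for that theorem. In \S\ref{section two slots} we prove that it is the only identity for two slots:

\begin{thmB}
Let $n\geq1$, and let $x$ be an element of the exterior $\dbF_p$-algebra on $a,c,b_1,d_1,\ldots,b_n,d_n$. The following conditions are equivalent:
\begin{enumerate}
\item[(a)]
$x$ vanishes on every solution in $H^1(F)$ of the equations $ab_i=cd_i$, $1\leq i\leq n$, for every field $F$ containing a root of unity of order $p$ (of order $4$ if $p=2$);
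\item[(b)]
the same holds for the single field $F=\dbC((t_1))\cdots((t_{2n}))$;
\item[(c)]
$x$ lies in the ideal generated by the elements $ab_i-cd_i$ and
\[
ab_{i_1}\cdots b_{i_p}-cd_{i_1}\cdots d_{i_p},\qquad i_1<\cdots<i_p.
\]
\end{enumerate}
\end{thmB}

The identities give obstructions which neither pure quadraticness nor Koszulity can see:

\begin{thmC}
Let $K=\dbF_{p^2}$, and consider $A=\dbF_p\oplus\bigoplus_{i\geq1}\Lam^i_K(K^{p+1})$ as a graded $\dbF_p$-algebra. Then $A$ is purely quadratic and Koszul, and $x^2=0$ for all $x\in A_1$. For every field $F$, every graded homomorphism $A\to H^*(F)$ is zero on $A_{p+1}\neq0$.
\end{thmC}

Furthermore, no collection of identities in a bounded number of degree $1$ variables can replace Theorem A:

\begin{thmD}
For every $m\geq1$ there is a finite graded-commutative $\dbF_p$-algebra $A$, generated in degree $1$, such that:
\begin{enumerate}
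\item[(a)]
every subalgebra generated by $m$ elements of $A_1$ is an exterior algebra, and so is the Galois cohomology ring of a field;
\item[(b)]
$A$ does not embed in $H^*(F)$, as a graded algebra, for any field $F$.
\end{enumerate}
\end{thmD}

Theorems C and D are proved in \S\ref{section algebras}.

The closest earlier identities come from the divided powers on Milnor $K$-theory (see \cite{Via}). For odd $p$, for instance, $\sum_{j=1}^px_jy_j=0$ implies $x_1y_1\cdots x_py_p=0$ for classes of degree $1$. Related phenomena in the stable cohomology of extraspecial groups are studied by Bogomolov, B\"ohning and Pirutka \cite{BBP}. However, divided power identities hold in exterior algebras over all commutative $\dbF_p$-algebras. The algebras in Theorems C and D are subalgebras of such exterior algebras, so they satisfy these identities.

Our method is to pass to the Kummer extension defined by $a_1,\ldots,a_r$. There a syzygy can be divided by $p$, and Hilbert's Theorem 90 (or its higher degree form) controls the result. Taking a trace then gives (\ref{Pi}). The idea of producing classes which vanish over all fields as corestrictions of Bockstein classes appears in \cite{Pey} in degree $3$ and in \cite{MS2} in degree $2$. The traces are evaluated as in the proof of the Chevalley--Warning theorem.

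These results are necessary conditions, and fall short of a characterization of Galois cohomology rings or of their subalgebras. In particular, we do not know whether Theorem B has an analog for $r\geq3$, and we do not decide Positselski's conjecture that the rings $H^*(F)$ themselves are Koszul when $F$ contains a root of unity of order $p$.

\section{Preliminaries}
\label{section preliminaries}

\subsection*{A) Cochains}
We use continuous inhomogeneous cochains, with the conventions of \cite{NSW}. The coboundary is denoted by $\partial$. In particular, $(\partial s)(g)=gs-s$ for a $0$-cochain $s$. The cup product is given by
\[
(uv)(g_1,\ldots,g_{d+e})=u(g_1,\ldots,g_d)\cdot g_1\cdots g_d\,v(g_{d+1},\ldots,g_{d+e}),
\]
and $\partial(uv)=(\partial u)v+(-1)^du\,\partial v$.

\subsection*{B) Galois cohomology}
Let $F$ contain a root of unity of order $p$, and put $G=G_F$. Write the cyclotomic character $\theta\colon G\to(\dbZ/p^2)^\times$ as $\theta=1+p\xi$, where $\xi\colon G\to\dbF_p$ is a homomorphism. For a $G$-module $M$ killed by $p^2$, let $M(d)$ denote $M$ with the action multiplied by $\theta^d$.

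Given a finite $G$-set $X$, let $P$ and $\tilde P$ be the $G$-modules of functions from $X$ to $\dbF_p$ and to $\dbZ/p^2$, respectively. For each $d$ there is an exact sequence
\begin{equation}
\label{Bockstein sequence}
0\to P\xrightarrow{\ p\ }\tilde P(d)\to P\to0.
\end{equation}
Denote its connecting homomorphism by $\beta_d$.

\begin{lem}
\label{lifting}
Let $d\geq1$ and let $\chi$ be a $d$-cocycle with values in $P$. Then:
\begin{enumerate}
\item[(a)]
$\chi$ lifts to a cocycle with values in $\tilde P(d)$;
\item[(b)]
$\beta_{d+1}(\chi)=\xi\chi$ in $H^{d+1}(G,P)$.
\end{enumerate}
\end{lem}
\begin{proof}
(a)\quad
By Shapiro's lemma, the map $H^d(G,\tilde P(d))\to H^d(G,P)$ is a direct sum of maps
\[
H^d(E,\mu_{p^2}^{\otimes d})\to H^d(E,\mu_p^{\otimes d}),
\]
with $E/F$ finite and separable. The right hand group is generated by symbols. This is Kummer theory for $d=1$, and the norm residue theorem \cite{Voe} in general. Symbols lift, so the map is surjective. Coboundaries lift as well, hence so does the cocycle $\chi$.

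(b)\quad
Take a lift $\tilde\chi$ as in (a), and regard it as a cochain with values in $\tilde P(d+1)$. This changes only the first term in the formula for the coboundary. Therefore
\[
\begin{split}
(\partial\tilde\chi)(g_0,\ldots,g_d)&=(\theta(g_0)-1)\,\theta(g_0)^d\,g_0\tilde\chi(g_1,\ldots,g_d)\\
&=p\,\xi(g_0)\,g_0\chi(g_1,\ldots,g_d).
\end{split}
\]
Thus $\partial\tilde\chi=p\,\xi\chi$.
\end{proof}

We will also use the fact that $\dbC((t_1))\cdots((t_N))$ has absolute Galois group $\hat\dbZ^N$. Its cohomology ring is therefore the exterior algebra $\Lam(\dbF_p^N)$.

\subsection*{C) Polynomial functions}
The following two facts are well known.

\begin{lem}
\label{sums}
Let $J\subseteq\{1,\ldots,r\}$, and let $h\in\dbF_p[s_1,\ldots,s_r]$ have degree $\leq|J|(p-1)$. Then the sum of $h$ over all values in $\dbF_p$ of the variables $s_j$, $j\in J$, is a constant. It equals $(-1)^{|J|}$ times the coefficient of $\prod_{j\in J}s_j^{p-1}$ in $h$.
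\end{lem}
\begin{proof}
The sum $\sum_{s\in\dbF_p}s^e$ is $-1$ if $e$ is a positive multiple of $p-1$, and is $0$ otherwise. By the bound on the degree, only the stated monomial contributes.
\end{proof}

\begin{lem}
\label{projective points}
A homogeneous polynomial in $\dbF_p[x_1,\ldots,x_r]$ which vanishes on $\dbF_p^r$ lies in the ideal generated by the elements $x_i^px_j-x_ix_j^p$.
\end{lem}
\begin{proof}
Call two monomials of the same degree equivalent if they involve the same variables and their exponents are congruent modulo $p-1$. Inequivalent monomials reduce, via $x_i^p=x_i$, to distinct monomials with all exponents $\leq p-1$. They therefore define linearly independent functions on $\dbF_p^r$.

It remains to see that equivalent monomials $x^e\neq x^{e'}$ are congruent modulo the ideal. Choose $i,j$ with $e_i>e'_i$ and $e_j<e'_j$. Then $e_i\geq p$ and $e_j\geq1$, so we may replace a factor $x_i^px_j$ of $x^e$ by $x_ix_j^p$. This decreases $\sum_l|e_l-e'_l|$, and we conclude by induction.
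\end{proof}

\section{Dividing a syzygy by $p$}
\label{section dividing}
We keep the assumptions of \S\ref{section preliminaries}B). Let $a_1,\ldots,a_r\colon G\to\dbF_p$ be homomorphisms; they need not be linearly independent. Put $a=(a_1,\ldots,a_r)$. From now on $P$ and $\tilde P$ are the rings of functions on $\dbF_p^r$ with values in $\dbF_p$ and $\dbZ/p^2$, with the action
\[
(gh)(s)=h(s+a(g)).
\]
We identify $\dbF_p$ with the constant functions in $P$. The coordinate functions $s_1,\ldots,s_r\in P$ satisfy $\partial s_j=a_j$.

Let $P_j\subseteq P$ be the subring of functions which depend only on $s_j$. Summation over $s_j$ is a $G$-homomorphism $\tr_j\colon P_j\to\dbF_p$. Set $\varepsilon=1$ if $p=2$, and $\varepsilon=0$ otherwise.

By Lemma \ref{lifting}(a), applied to a one-point set, $a_j$ lifts to a cocycle $\tilde a_j$ with values in $\dbZ/p^2(1)$. Let $\tilde s_j\in\tilde P(1)$ be the lift of $s_j$ with values in $\{0,\ldots,p-1\}$. The cocycle $\tilde a_j-\partial\tilde s_j$ vanishes modulo $p$, and its values depend only on $s_j$. Hence
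\begin{equation}
\label{alpha}
\tilde a_j-\partial\tilde s_j=p\,\alpha_j
\end{equation}
for a $1$-cocycle $\alpha_j$ with values in $P_j$. In terms of Kummer theory, $\alpha_j$ is the class of a $p$th root of an element representing $a_j$.

\begin{lem}
\label{norm of root}
One has $\tr_j(\alpha_j)=a_j+\varepsilon\xi$.
\end{lem}
\begin{proof}
Summing (\ref{alpha}) over $s_j$ gives
\[
p\,\tr_j(\alpha_j)=p\,\tilde a_j-(\theta-1)\binom p2=p\Bigl(a_j-\binom p2\xi\Bigr).
\]
Finally, $-\binom p2\equiv\varepsilon\pmod p$.
\end{proof}

Now let $(b_1,\ldots,b_r)$ be a syzygy of degree $d$. Represent each $b_j$ by a cocycle, denoted by the same letter. Choose a $d$-cochain $e$ with values in $\dbF_p$ such that $\partial e=-\sum_ja_jb_j$. Then
\begin{equation}
\label{chi}
\chi=e+\sum_{j=1}^rs_jb_j
\end{equation}
is a $d$-cocycle with values in $P$. We call it a cocycle \textbf{attached} to the syzygy. Its values are polynomials of degree $\leq1$.

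\begin{prop}
\label{division}
There exists $\eta\in H^{d+1}(G,\dbF_p)$ such that
\[
\sum_{j=1}^r\alpha_jb_j=\eta-\xi\chi\qquad\text{in }H^{d+1}(G,P).
\]
\end{prop}
\begin{proof}
Use Lemma \ref{lifting}(a) to lift each $b_j$ to a cocycle $\tilde b_j$ with values in $\dbZ/p^2(d)$. Lift $e$ to a cochain $\tilde e$ with values in $\dbZ/p^2(d+1)$. The cocycle $\partial\tilde e+\sum_j\tilde a_j\tilde b_j$ vanishes modulo $p$. It therefore equals $p\eta$ for a cocycle $\eta$ with values in $\dbF_p$.

The cochain $\tilde\chi=\tilde e+\sum_j\tilde s_j\tilde b_j$ has values in $\tilde P(d+1)$ and lifts $\chi$. By (\ref{alpha}),
\[
\partial\tilde\chi=\partial\tilde e+\sum_j(\tilde a_j-p\alpha_j)\tilde b_j=p\Bigl(\eta-\sum_j\alpha_jb_j\Bigr).
\]
Thus $\beta_{d+1}(\chi)=\eta-\sum_j\alpha_jb_j$. Now compare this with Lemma \ref{lifting}(b).
\end{proof}

We know nothing about $\eta$, except that it has constant coefficients. This will be enough for it to disappear under the trace.

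\section{The identities}
\label{section identities}

\begin{proof}[Proof of Theorem A]
If $F$ has characteristic $p$, then $H^i(F)=0$ for $i\geq2$, and there is nothing to prove. Otherwise $[F(\mu_p):F]$ is prime to $p$, so restriction to $F(\mu_p)$ is injective. We may therefore work in the setting of \S\ref{section dividing}.

For $0\leq i\leq k$, let $\chi_i$ be a cocycle attached to $(b_{i1},\ldots,b_{ir})$. Consider the cocycles
\[
\Psi=\chi_1\cdots\chi_k,\qquad C_j=\sum_{f\in\calF_j}b_{1,f(1)}\cdots b_{k,f(k)}.
\]
Thus $\Pi=\sum_ja_jb_{0j}C_j$. Translations do not change the linear part of a polynomial of degree $\leq1$. Hence the values of $\Psi$ are polynomials of degree $\leq k$, with degree $k$ part
\begin{equation}
\label{top part}
\sum_{j_1,\ldots,j_k}s_{j_1}\cdots s_{j_k}\,b_{1j_1}\cdots b_{kj_k}.
\end{equation}
A similar statement holds for $\chi_0\Psi$, with $k+1$ in place of $k$.

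Let $\Tr\colon P\to\dbF_p$ be summation over $\dbF_p^r$. Apply Proposition \ref{division} to the syzygy with index $0$, multiply on the right by $\Psi$, and apply $\Tr$. We obtain the equality
\begin{equation}
\label{traced}
\sum_{j=1}^r\Tr(\alpha_jb_{0j}\Psi)=\eta\,\Tr(\Psi)-\xi\,\Tr(\chi_0\Psi)
\end{equation}
in $H^*(F)$. We evaluate each of its terms on the level of cochains.

Let $\Tr'_j\colon P\to P_j$ be summation over all variables other than $s_j$. It is a $P_j$-linear $G$-homomorphism, and $\Tr=\tr_j\circ\Tr'_j$. The coefficient of $\prod_{l\neq j}s_l^{p-1}$ in (\ref{top part}) is $C_j$. So Lemma \ref{sums} gives $\Tr'_j(\Psi)=(-1)^{r-1}C_j$, which has constant values. By Lemma \ref{norm of root},
\[
\Tr(\alpha_jb_{0j}\Psi)=(-1)^{r-1}\tr_j(\alpha_j)\,b_{0j}C_j=(-1)^{r-1}(a_j+\varepsilon\xi)\,b_{0j}C_j.
\]

Next, $k<r(p-1)$, so $\Tr(\Psi)=0$ by Lemma \ref{sums}.

If $p$ is odd, then also $k+1<r(p-1)$, and therefore $\Tr(\chi_0\Psi)=0$. In this case (\ref{traced}) reads $(-1)^{r-1}\Pi=0$.

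If $p=2$, then $k+1=r$. By Lemma \ref{sums}, $\Tr(\chi_0\Psi)$ is the coefficient of $s_1\cdots s_r$ in $\chi_0\Psi$, which is $\sum_jb_{0j}C_j$. In this case (\ref{traced}) reads
\[
\Pi+\xi\sum_jb_{0j}C_j=\xi\sum_jb_{0j}C_j,
\]
and again $\Pi=0$.
\end{proof}

\begin{cor}
\label{two slot corollary}
Let $F$ be a field and $a,c\in H^1(F)$. For $1\leq i\leq p$, let $b_i,d_i$ be classes of the same positive degree with $ab_i=cd_i$. Then
\[
ab_1\cdots b_p=cd_1\cdots d_p.
\]
\end{cor}
\begin{proof}
Apply Theorem A with $r=2$ to the $p$ syzygies $(b_i,-d_i)$ of $a,c$. As $(-1)^{p-1}=1$ in $\dbF_p$, it gives
\[
ab_1\,d_2\cdots d_p=cd_1\,b_2\cdots b_p.
\]
Now substitute $ab_1=cd_1$ on both sides.
\end{proof}

\begin{rems}
(1)\quad
When the $b_{0j}$ have degree $1$, Lemma \ref{lifting} is needed only for $d=1$. So in this case the only input from field theory is Hilbert's Theorem 90 for the finite extensions of $F$.

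\medskip

(2)\quad
For $p=2$, the class $\Pi$ is the determinant of the $r\times r$ matrix obtained from $(b_{ij})$ by replacing each entry $b_{0j}$ of its first row by $a_jb_{0j}$.

\medskip

(3)\quad
Let $p=2$, and assume in Corollary \ref{two slot corollary} that all classes have degree $1$. The common slot theorem \cite[Ch.\ III]{Lam} gives $x\in H^1(F)$ with $ab_1=ax=cx=cd_1$. Then $ab_1b_2=xab_2=xcd_2=cd_1d_2$, which is an independent proof of this case.
\end{rems}

\section{Two slots}
\label{section two slots}
Let $U$ be a finite-dimensional $\dbF_p$-vector space with dual $U^\vee$, and let $A$ be a graded-commutative $\dbF_p$-algebra. Suppose that we are given a linear map $U\to A_1$, which we omit from the notation. We call a linear map $\sigma\colon U\to A_d$, $d\geq1$, \textbf{symmetric} if $u\sigma(v)=v\sigma(u)$ for all $u,v\in U$.

For symmetric maps $\sigma_1,\ldots,\sigma_n$, the product
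\[
u_0\,\sigma_1(u_1)\cdots\sigma_n(u_n)
\]
is unchanged when $u_0$ and $u_i$ are interchanged. Indeed, moving $\sigma_i(u_i)$ next to $u_0$ produces a sign which does not depend on the $u$'s. These transpositions generate the symmetric group, so the product defines a linear map
\[
\Theta\colon\Sym^{n+1}(U)\to A.
\]
We view elements of $\Sym^{n+1}(U)$ as homogeneous polynomials on $U^\vee$. In Galois cohomology, $\Theta$ only depends on their values at the $\dbF_p$-rational points:

\begin{prop}
\label{rational points}
Suppose that $A=H^*(F)$ for a field $F$. Then there are classes $\Theta_\lambda\in H^*(F)$, $\lambda\in U^\vee$, such that for all $u_0,\ldots,u_n\in U$,
\[
u_0\,\sigma_1(u_1)\cdots\sigma_n(u_n)=\sum_{\lambda\in U^\vee}\lambda(u_0)\cdots\lambda(u_n)\,\Theta_\lambda.
\]
\end{prop}
\begin{proof}
Let $u,v\in U$. If $n\geq p$, then Corollary \ref{two slot corollary} gives
\[
u\,\sigma_1(v)\cdots\sigma_p(v)=v\,\sigma_1(u)\cdots\sigma_p(u).
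\]
Hence $\Theta$ is zero on all multiples of $u^pv-uv^p$ of degree $n+1$. If $n<p$, there are no nonzero such multiples. By Lemma \ref{projective points}, $\Theta$ factors through the image of $\Sym^{n+1}(U)$ in the space of functions $U^\vee\to\dbF_p$. Extend it linearly to this whole space, and let $\Theta_\lambda$ be the image of the characteristic function of $\{\lambda\}$.
\end{proof}

\begin{proof}[Proof of Theorem B]
(a)$\Rightarrow$(b) is trivial, and (c)$\Rightarrow$(a) follows from Corollary \ref{two slot corollary}.

(b)$\Rightarrow$(c):\quad
Let $A$ be the quotient of the exterior algebra by the ideal in (c), and let $U$ have basis $a,c$. The maps $\sigma_i\colon U\to A_1$ given by $\sigma_i(a)=d_i$ and $\sigma_i(c)=b_i$ are symmetric. For $S\subseteq\{1,\ldots,n\}$, the maps $\sigma_i$, $i\in S$, taken in increasing order, define
\[
\Theta_S\colon\Sym^{|S|+1}(U)\to A.
\]
By the defining relations of $A$, the map $\Theta_S$ is zero on the multiples of $a^pc-ac^p$. So by Lemma \ref{projective points},
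\begin{equation}
\label{vanishing}
\Theta_S(h)=0\quad\text{whenever $h$ vanishes on $U^\vee$.}
\end{equation}

Multiplying $ab_i=cd_i$ by $c$, $a$, $d_i$, $b_i$ in turn, we find that
\[
acb_i=acd_i=ab_id_i=cb_id_i=0
\]
in $A$. The image of $x$ in $A$ can therefore be written as
\[
x_0+\kappa\,ac+\sum_S\Theta_S(h_S),
\]
where $x_0$ is an exterior polynomial in the $b_i,d_i$, $\kappa\in\dbF_p$, and $h_S\in\Sym^{|S|+1}(U)$.

The cohomology ring of the field in (b) is $\Lam(\dbF_p^{2n})$. By Corollary \ref{two slot corollary}, every solution of $ab_i=cd_i$ in $\dbF_p^{2n}$ defines a homomorphism $A\to\Lam(\dbF_p^{2n})$. By (b), it kills $x$. We use three kinds of solutions.

First take $a=c=0$, with the $b_i,d_i$ linearly independent. This gives $x_0=0$.

Next take $b_i=d_i=0$, with $a,c$ linearly independent. This gives $\kappa=0$.

Finally, choose linearly independent $e_0,\ldots,e_n\in\dbF_p^{2n}$. For $\lambda\in U^\vee$, send $u$ to $\lambda(u)e_0$ and $\sigma_i(u)$ to $\lambda(u)e_i$. Then $\Theta_S(h_S)$ is sent to $h_S(\lambda)\,e_0\prod_{i\in S}e_i$. The monomials $e_0\prod_{i\in S}e_i$ are linearly independent, so $h_S(\lambda)=0$ for all $S$ and $\lambda$. By (\ref{vanishing}), $x$ is zero in $A$.
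\end{proof}

\section{Algebras that do not embed in Galois cohomology}
\label{section algebras}
In this section $K=\dbF_{p^2}$, and $\tau$ is a fixed element of $K\setminus\dbF_p$. Thus $\tau^p\neq\tau$.

\begin{proof}[Proof of Theorem C]
Put $M=K^{p+1}=A_1$. Clearly $x^2=0$ for $x\in M$. Let $\bar M=\{\bar x\mid x\in M\}$ be the conjugate $K$-vector space.

Since $K\otimes_{\dbF_p}K\cong K\times K$, we have
\[
A\otimes_{\dbF_p}K\cong K\oplus\Lam_K^{>0}(M)\oplus\Lam_K^{>0}(\bar M),
\]
where the last two summands annihilate each other. This is the direct sum of two exterior algebras in the sense of \cite[Ch.\ 3, \S1]{PP}, so it is Koszul. Koszulity is unaffected by extension of scalars. Hence $A$ is Koszul, and in particular quadratic.

Next, the map $x\otimes y\mapsto(x\otimes y,\,x\otimes\bar y)$ is an isomorphism
\[
M\otimes_{\dbF_p}M\cong(M\otimes_KM)\oplus(M\otimes_K\bar M).
\]
The kernel of the product $M\otimes_{\dbF_p}M\to A_2$ corresponds to the sum of the second summand and the $K$-span of all $x\otimes x$ in the first. By polarization, $M\otimes_K\bar M$ is the $K$-span of all $x\otimes\bar x$. For $0\neq x\in M$, the subspace $Kx\otimes_{\dbF_p}Kx$ corresponds to $K(x\otimes x)\oplus K(x\otimes\bar x)$. So the kernel is spanned by the pure tensors $\mu x\otimes\nu x$ with $\mu,\nu\in K$, and $A$ is purely quadratic.

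Finally, let $\varphi\colon A\to H^*(F)$ be a graded homomorphism. For $x_0,\ldots,x_p\in M$ put
\[
a=\tau x_0,\qquad c=x_0,\qquad b_i=x_i,\qquad d_i=\tau x_i\qquad(1\leq i\leq p).
\]
Then $ab_i=cd_i$ in $A$. By Corollary \ref{two slot corollary}, $\varphi$ kills
\[
ab_1\cdots b_p-cd_1\cdots d_p=(\tau-\tau^p)\,x_0x_1\cdots x_p.
\]
Every element of the one-dimensional $K$-space $A_{p+1}$ has this form.
\end{proof}

We now turn to arbitrary $r\geq2$, with $k=(r-1)(p-1)$ as before. Let $V$ be the $\dbF_p$-vector space with basis $a_j,b_{ij}$, where $0\leq i\leq k$ and $1\leq j\leq r$. Put $N=\dim V$. In $\Lam(V)$ consider the elements
\[
\omega_i=\sum_{j=1}^ra_jb_{ij},\qquad 0\leq i\leq k,
\]
and the element $\Pi$ given by (\ref{Pi}). Let $\Phi$ be the finite set of graded $\dbF_p$-algebra homomorphisms $\Lam(V)\to\Lam_K(K^N)$ which kill all the $\omega_i$.

\begin{lem}
\label{not formal}
There exists $\varphi\in\Phi$ such that $\varphi(\Pi)\neq0$ and $\varphi(a_1),\ldots,\varphi(a_r)$ are proportional over $K$.
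\end{lem}
\begin{proof}
Put $x=(1,\tau,0,\ldots,0)\in K^r$ and
\[
y_0=y_1=\cdots=y_{p-1}=(-\tau,1,0,\ldots,0).
\]
Let $y_p,\ldots,y_k$ be the last $r-2$ standard basis vectors of $K^r$, each repeated $p-1$ times. Then $\sum_jx_jy_{ij}=0$ for every $i$. Choose linearly independent $e,e_0,\ldots,e_k\in K^N$, and set $\varphi(a_j)=x_je$ and $\varphi(b_{ij})=y_{ij}e_i$. Then $\varphi\in\Phi$.

Only $j=1,2$ contribute to $\varphi(\Pi)$, and for each of them exactly one $f\in\calF_j$ contributes. Hence
\[
\varphi(\Pi)=\bigl(-\tau+\tau(-\tau)^{p-1}\bigr)\,ee_0\cdots e_k=(\tau^p-\tau)\,ee_0\cdots e_k\neq0.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem D]
Take $r=2m$, and let $A$ be the image of $\Lam(V)$ in $\prod_{\varphi\in\Phi}\Lam_K(K^N)$. In $A$ all the $\omega_i$ vanish, whereas $\Pi\neq0$ by Lemma \ref{not formal}. So (b) follows from Theorem A.

To prove (a), it suffices to show that $\Lam(S)\to A$ is injective for every subspace $S\subseteq V$ of dimension $\leq m$. For $s\in\dbF_p^r$ write $a(s)=\sum_js_ja_j$ and $b_i(s)=\sum_js_jb_{ij}$. Given an $m$-dimensional subspace $L\subseteq\dbF_p^r$, let $L^\perp$ be its orthogonal complement for the standard pairing, and put
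\[
V_L=a(L^\perp)+\sum_{i=0}^kb_i(L).
\]
Choose a basis $s^{(1)},\ldots,s^{(r)}$ of $\dbF_p^r$ whose first $m$ members span $L$, and let $x^{(1)},\ldots,x^{(r)}$ be the dual basis. Then $\omega_i=\sum_la(x^{(l)})\,b_i(s^{(l)})$, and each summand has a factor in $V_L$. Therefore the projection $\Lam(V)\to\Lam(V/V_L)$, followed by an embedding in $\Lam(\dbF_p^N)\subseteq\Lam_K(K^N)$, belongs to $\Phi$. It is thus enough to find $L$ with $S\cap V_L=0$.

Choose $L$ uniformly at random. A given nonzero vector of $\dbF_p^{2m}$ lies in $L$ with probability
\[
\frac{p^m-1}{p^{2m}-1}=\frac1{p^m+1},
\]
and the same is true for $L^\perp$. An element $a(x)+\sum_ib_i(s_i)$ of $V$ lies in $V_L$ only if $x\in L^\perp$ and all $s_i\in L$. If the element is nonzero, this happens with probability at most $1/(p^m+1)$. Since $S$ has fewer than $p^m$ nonzero elements, some $L$ satisfies $S\cap V_L=0$.
\end{proof}

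We conclude by translating Theorem A into a statement on finite quotients of $(G_F)_{[3]}$.

\begin{exam}
Let $\Gamma$ be the group of all block matrices
\[
\begin{pmatrix}
1&x&z\\
0&I_r&Y\\
0&0&I_{k+1}
\end{pmatrix}
\]
over $\dbF_p$. Its Frattini subgroup is central, and its exponent is $p$ for $p$ odd and $4$ for $p=2$. So in the notation of \cite{EM} we have $\Gamma_{(3)}=1$, and every homomorphism $G_F\to\Gamma$ factors through $(G_F)_{[3]}$.

The entries of $x$ and $Y$ form a basis $a_j,b_{ij}$ of $H^1(\Gamma,\dbF_p)$, which we identify with $V$. The entries of $z$ satisfy $\partial z_i=-\omega_i$. By Theorem A, the decomposable class $\Pi\in H^{k+2}(\Gamma,\dbF_p)$ is killed by every homomorphism $G_F\to\Gamma$, for every field $F$.

On the other hand, $\Pi$ does not lie in the ideal of $\Lam(V)$ generated by the $\omega_i$ and their divided powers
\[
\gamma_n(\omega_i)=\sum_{j_1<\cdots<j_n}a_{j_1}b_{ij_1}\cdots a_{j_n}b_{ij_n},\qquad n\geq2.
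\]
Indeed, the homomorphism $\varphi$ of Lemma \ref{not formal} kills all these elements, but does not kill $\Pi$. Thus a finite quotient of $(G_F)_{[3]}$ can force more relations in Galois cohomology than are generated by its own degree $2$ relations and their divided powers.
\end{exam}

\end{document}
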